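\documentclass{article}
\title{Squaring the Hoffman bound: balloons in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
How dense can an independent set in a Cayley graph be, if it is a factor of an i.i.d.\ process?
The Hoffman bound says that its density is at most the spectral radius $\rho$.
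We replace $\rho$ by $\rho^2$, up to logarithmic factors.
This holds for all factors under a covering condition of Nagata dimension type, and for factors of bounded radius on every Cayley graph.
Nothing is assumed about short cycles, and the exponent $2$ is best possible.

It follows that in a non-flat symmetric space of non-positive curvature, of any rank, no Poisson factor packs large balls much better than the simplest greedy rule.
We deduce that the balloon process of Angel, Ray and Spinka is transient in all these spaces, with the same sharp constant as on a tree.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a homogeneous Riemannian manifold with distance $d$, volume $\mu$ and origin $o$, and let $V(r)$ be the volume of a ball of radius $r$.
In the \textbf{Poisson balloon process} of Angel, Ray and Spinka \cite{ARS}, every point of a Poisson process on $\Omega$ is the center of a balloon whose radius grows at unit speed, and two balloons are discarded as soon as they meet.
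Write $\Pi_t$ for the set of centers that remain at time $t$, and $R_t:=d(o,\Pi_t)$.
The process is \textbf{transient} if almost surely each point of $\Omega$ eventually stays uncovered, and \textbf{recurrent} if almost surely each point is covered at arbitrarily late times.

It is shown in \cite{ARS} that the process is recurrent in Euclidean space, and transient on regular trees and in the hyperbolic plane.
On trees $\liminf R_t/t=2$, while in the hyperbolic plane this limit is placed between $1.44$ and $2$.
Its value there, and transience in higher dimensions, were left open.

Call $\Omega$ a \textbf{non-flat symmetric space} if it is a simply connected Riemannian symmetric space of non-positive curvature other than a Euclidean space.
Examples are $\HH^m$, $\HH^2\times\R$, $\HH^2\times\HH^2$ and $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$ for $m\ge2$.

\begin{thm}\label{thm:balloons}
The Poisson balloon process on a non-flat symmetric space is transient, for every intensity.
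Almost surely $R_t\ge 2t-O(\log t)$, and
\[ \liminf_{t\to\infty}\frac{R_t}{t}=2. \]
\end{thm}

As in \cite{ARS}, the lower bound uses only two properties of $\Pi_t$.
It is \textbf{$2t$-separated}, meaning that its points are more than $2t$ apart.
It is also a \textbf{Poisson factor}, that is, an isometry-equivariant function of a Poisson process with i.i.d.\ marks.

\begin{thm}\label{thm:packing}
For every non-flat symmetric space there is a constant $C$ such that, for all large $r$, the supremum $\lambda^*(r)$ of the intensities of $r$-separated Poisson factors satisfies
\[ \frac1{2V(r)}\le\lambda^*(r)\le\frac{r^C}{V(r)}. \]
\end{thm}

Disjointness of the balls alone gives $\lambda^*(r)\le1/V(r/2)$, which is roughly the square root of the truth.
In \cite{ARS} the missing square is found by counting separated sets in random regular graphs, and this ties the argument to trees.
Our main result is that the square is a general spectral phenomenon.

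Let $G$ be a Cayley graph of degree $D\ge2$ of a group $\Gamma$, with identity $o$.
Its \textbf{spectral radius} $\rho$ is the norm on $\ell^2(\Gamma)$ of the transition matrix of simple random walk.
A random set $A\subset\Gamma$ is a \textbf{factor of i.i.d.}\ if it is a $\Gamma$-equivariant measurable function of i.i.d.\ labels $(Y_z)_{z\in\Gamma}$, and its \textbf{density} is $\P(o\in A)$.
The factor has \textbf{radius $L$} if the labels in the ball $B(o,L)$ determine whether $o\in A$.
For integers $n,L\ge1$, an \textbf{$(n,L)$-cover} of $G$ is a family of vertex sets of diameter at most $L$, such that every edge is contained in one of the sets and every vertex lies in at most $n$ of them.
The family need not be invariant in any sense.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $A,A'\subset\Gamma$ be factors of the same i.i.d.\ labels, with densities $\alpha,\alpha'$.
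Suppose that either
\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item $G$ has an $(n,L)$-cover, or
\item $A$ and $A'$ have radius $L\ge1$, in which case put $n=1$.
\end{enumerate}
If $0<\eps<1$ and
\begin{equation}\label{eq:hyp}
\min\{\alpha,\alpha'\}\ \ge\ C\eps^{-4}n^4L^2\,\rho^2\log^6D,
\end{equation}
then
\[ \frac1D\sum_{g\sim o}\P(o\in A,\ g\in A')\ \ge\ (1-\eps)\,\alpha\alpha'. \]
\end{thm}

\begin{cor}\label{cor:indep}
Suppose that $G$ has an $(n,L)$-cover, and let $\alpha_*:=Cn^4L^2\rho^2\log^6D$ for a suitable absolute constant $C$.
Then every factor of i.i.d.\ independent set has density at most $\alpha_*$, and so does every factor of i.i.d.\ site percolation with only finite clusters.
Every factor of i.i.d.\ proper coloring uses at least $1/\alpha_*$ colors.
\end{cor}

The covering condition is mild in geometric examples.
If $\Gamma$ acts properly and cocompactly by isometries on a proper geodesic space of finite Nagata dimension, then the Cayley graphs that join orbit points at distance at most $r$ have $(n,L)$-covers, with $n$ and $L$ independent of the large parameter $r$.
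Symmetric spaces of non-positive curvature, Euclidean buildings, products of trees and hyperbolic groups all have finite Nagata dimension \cite{LS}.
We do not know whether the condition can be dropped for factors of unbounded radius.

The exponent $2$ cannot be increased: every Cayley graph has a factor of i.i.d.\ independent set of density $1/(D+1)$, and $\rho^2\le4/D$ on a tree.
Nor is there a matching upper bound on the number of edges.
Indeed, join the vertices of a regular tree at distance at most $r$, and let $A=A'$ be a union of balls of radius $\lfloor r/2\rfloor$ around a sparse Bernoulli set.
The average in Theorem~\ref{thm:main} is then at least of order $\alpha D^{-1/2}$, which far exceeds $\alpha^2$ when $\alpha\ll D^{-1/2}$.

Two general bounds on independent sets precede Corollary~\ref{cor:indep}.
The first is the Hoffman bound $\rho/(1+\rho)$ of Lyons and Nazarov \cite{LN} and Conley and Kechris \cite{CK}.
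The second is the entropy bound of Cs\'oka, Harangi and Vir\'ag \cite{CHV}.
It is of order $\iota\log(1/\iota)$ for small $\iota$, where $1-\iota$ is the normalized edge Cheeger constant, and $\rho^2/2\le\iota\le\rho$.
This is very effective when finite subgraphs are sparse.
In packing problems, however, a ball of radius $r/2$ is a clique, and neither bound improves on disjointness of the balls.
On trees, bounds with better logarithmic factors than ours are due to Bollob\'as \cite{Bol}, Rahman and Vir\'ag \cite{RV}, Rahman \cite{Rah} and \cite{ARS}.
Bowen, Michelen and Perkins \cite{BMP} used entropy theory of free groups to show that Poisson factor packings of $\HH^2$ by large balls are not optimal.

Like \cite{CHV}, we reveal the labels gradually and use mass transport.
We do so with Brownian motions, in the manner of F\"ollmer \cite{Fol} and of Eldan's stochastic localization \cite{Eld}; Nam, Sly and Zhang \cite{NSZ} used a related scheme to construct factors of i.i.d.
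The new step is a pruning of the graph that preserves its expansion as the sets thin out.
Section~\ref{sec:basics} sets up the martingales, Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:balloons} proves Theorems~\ref{thm:balloons} and~\ref{thm:packing}.
There we also treat stable matchings and balloons with random growth rates.

\section{Martingale basics}\label{sec:basics}

In this section and the next we work in the setting of Theorem~\ref{thm:main}.
Put $\lambda:=\min\{\alpha,\alpha'\}$ and $\ell:=\log D$.
The walk returns in two steps with probability $1/D$, so $\rho^2\ge1/D$.
As $\lambda\le1$, a large choice of $C$ in \eqref{eq:hyp} ensures that
\begin{equation}\label{eq:large}
\lambda\ge1/D,\qquad D\ge20/\eps,\qquad \ell\ge1 .
\end{equation}

To treat $A$ and $A'$ alike, we pass to the graph $\hat G$ on $\Gamma\times\{1,2\}$ in which $(g,1)\sim(g',2)$ whenever $g\sim g'$.
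It has degree $D$ and spectral radius $\rho$, and $\Gamma$ acts freely on its vertices with orbit representatives $O:=\{(o,1),(o,2)\}$.
The letters $x,y$ will denote vertices of $\hat G$, while $z\in\Gamma$ indexes the labels.
The sets
\[ U_z:=B(z,L+1)\times\{1,2\} \]
are called \textbf{windows}.
With $N:=D^{L+2}$, a window has at most $2N$ vertices, and a vertex lies in at most $N$ windows.

Let $F_{(g,1)}:=\one_{g\in A}/\alpha$ and $F_{(g,2)}:=\one_{g\in A'}/\alpha'$.
Our goal is to show that
\begin{equation}\label{eq:goal}
\frac1{2D}\sum_{x\in O}\sum_{y\sim x}\E[F_xF_y]\ \ge\ 1-\eps .
\end{equation}
We prove this for every equivariant function $F$ of the labels with $\E F_x=1$ and $0\le F_x\le1/\lambda$, of radius $L$ in case (b).

We may take the labels to be standard Gaussians.
Replace each $F_x$ by its conditional expectation given the labels in a large ball around it, apply the Ornstein--Uhlenbeck semigroup for a short time, and take a convex combination with the constant $1$.
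These operations preserve the properties just listed, and can be made to change $F_x$ arbitrarily little in $L^2$.
Thus we may assume that $F_x$ is a smooth function of finitely many labels, has bounded gradient, and is bounded away from zero.

Write $Y_z=W^z_1$ for independent Brownian motions $(W^z_t)_{0\le t\le1}$, with joint filtration $(\mathcal F_t)$.
Let $f_t(x):=\E[F_x\mid\mathcal F_t]$, so that $f_0=1$ and $0<f_t\le1/\lambda$.
By It\^o's formula,
\[ df_t(x)=f_t(x)\sum_z a^z_t(x)\,dW^z_t,\qquad\text{where}\quad a^z_t(x):=\frac{\E[\partial_zF_x\mid\mathcal F_t]}{f_t(x)} . \]
The coefficients $a^z_t(x)$ are bounded and equivariant, and for each $x$ they vanish for all $z$ outside a fixed finite set.
Hence all stochastic integrals below are true martingales.
Define the \textbf{covariation} and the \textbf{overlap} of two vertices by
\[ b_t(x,y):=\int_0^t\sum_z a^z_u(x)a^z_u(y)\,du,\qquad c_t(x,y):=\int_0^t\sum_z |a^z_u(x)|\,|a^z_u(y)|\,du . \]
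A dot denotes the time derivative.
We have $|\dot b_t|\le\dot c_t$, and $c_t$ is positive semidefinite, being a Gram matrix.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item For every vertex $x$ we have $\E\int_0^1f_t(x)\dot c_t(x,x)\,dt\le2\ell$.
\item For any vertices $x_1,\dots,x_k$, repetitions allowed, the process
\[ \prod_{i=1}^kf_t(x_i)\cdot\exp\Big(-\sum_{i<j}b_t(x_i,x_j)\Big) \]
is a bounded martingale. With $c_t$ in place of $b_t$ it is a supermartingale.
\end{enumerate}
\end{lemma}

\begin{proof}
By It\^o's formula the quantity in (i) equals $2\E[F_x\log F_x]$, and $F_x\le D$.
The process in (ii) is the stochastic exponential of $\sum_{i,z}\int a^z(x_i)\,dW^z$.
Replacing $b_t$ by $c_t$ multiplies it by a positive non-increasing process.
\end{proof}

For an edge $xy$ of $\hat G$, consider the martingale
\[ m_t(x,y):=f_t(x)f_t(y)e^{-b_t(x,y)}, \]
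and let $\Q^{xy}$ be the probability measure with density $m_1(x,y)$ with respect to $\P$.
By Girsanov's theorem, under $\Q^{xy}$ each $W^z$ has drift $a^z_t(x)+a^z_t(y)$.
Informally, $\Q^{xy}$ steers the labels so as to put both ends of the edge into the sets.
Finally, let $\Q$ be the law obtained by choosing $x\in O$ uniformly, then a uniform neighbor $y$ of $x$, and then the Brownian motions according to $\Q^{xy}$.
By translation invariance, exchanging $x$ and $y$ does not change the $\Q$-probability of a $\Gamma$-invariant event.
The left side of \eqref{eq:goal} equals $\E_\Q\, e^{b_1(x,y)}$, so it suffices to show that $c_1(x,y)$ is small with high $\Q$-probability.

\section{Sparse factors of i.i.d.\ in Cayley graphs}\label{sec:main}

Here is the idea of the proof.
At time $t$, the vertices that are still candidates for membership in $A$ or $A'$ have some density $\beta$, which decreases from $1$ towards $\lambda$.
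As long as the graph of candidates has small spectral radius, the two ends of a typical edge acquire little overlap.
For an arbitrary set of density $\beta$ this spectral radius may be as large as $\rho/\beta$, and the argument stops at the Hoffman bound.

To go further we use a feedback.
A small spectral radius also implies that two typical neighbors of a vertex acquire little overlap.
This passes to every second vertex of a long walk, so walks can be counted as if one of the two sets were a Bernoulli percolation.
The count shows that the spectral radius stays small as long as $\rho/\sqrt\beta$ does.
All of this is true only after the atypical edges are deleted, and we now specify which edges these are.

Put
\begin{equation}\label{eq:param}
\eta:=\frac\eps5,\qquad k:=\lceil10L\ell\rceil,\qquad \Lambda:=\frac{8\ell}\eta,\qquad s:=\frac{\eta^2}{200\,kn^2\ell^2}.
\end{equation}
For $C$ large, \eqref{eq:hyp} gives $\lambda s^2\ge30\rho^2$.
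For a window $U$, let
\[ Z_t(U):=D^{-2k}\sum\ \prod_{i=1}^kf_t(x_i)\cdot\exp\Big(-\sum_{1\le i<j\le k}c_t(x_i,x_j)\Big), \]
where the outer sum is over all walks $(x_0,y_1,x_1,\dots,y_k,x_k)$ in $\hat G$ that stay in $U$.
By Lemma~\ref{lem:basic} this is a non-negative supermartingale.
Since $11/30<1/e$,
\begin{equation}\label{eq:Z0}
Z_0(U)\le|U|\,\rho^{2k}\le 2Ne^{-k}\,(\lambda s^2/11)^k<(\lambda s^2/11)^k .
\end{equation}

We define a decreasing family $(H_t)_{0\le t\le1}$ of subgraphs of $\hat G$, starting from $H_0=\hat G$.
Let $\delta$ be the reciprocal of a large integer, to be chosen last.
For $x\sim y$ let $J_0(x,y):=0$, and for $i\delta<t\le(i+1)\delta$ let
\[ J_t(x,y):=\frac1D\sum_{x':\,x'y\in H_{i\delta}}f_t(x')\,e^{-b_t(x',y)}\,c_t(x,x') . \]
This measures the overlap of $x$ with the neighbors of $y$.
The edge $xy$ is \textbf{deleted} at the first time $\tau_{xy}$ at which one of the following holds:
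\begin{enumerate}[label=(R\arabic*),itemsep=1pt]
\item $c_t(x,x)\ge\Lambda$ or $c_t(y,y)\ge\Lambda$;
\item $c_t(x,y)\ge\eta$;
\item $J_t(x,y)\ge s/(2k)$ or $J_t(y,x)\ge s/(2k)$;
\item $Z_t(U)\ge(\lambda s^2/11)^k$ for some window $U$ containing $x$ and $y$.
\end{enumerate}
We put $\tau_{xy}:=\infty$ if there is no such time in $[0,1]$, and $H_t:=\{xy:\tau_{xy}>t\}$.

The only purpose of $\delta$ is to make this definition non-circular.
It proceeds by induction on $i$ and yields an equivariant family of stopping times.
All the quantities in the rules start below their thresholds.
They are continuous, except that $J$ may jump down just after a multiple of $\delta$.
So they are at most their thresholds up to and including time $\tau_{xy}\wedge1$.

The graph of candidates is represented by the symmetric matrix
\[ T_t(x,y):=\frac1D\sqrt{f_t(x)f_t(y)}\ \one_{xy\in H_t}. \]

\begin{prop}\label{prop:norm}
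For every $t$ and every window $U$, the restriction of $T_t$ to $U\times U$ has norm at most $s$.
\end{prop}

\begin{prop}\label{prop:few}
We have $\Q(\tau_{xy}\le1)\le4\eta$, provided $\delta$ is small enough.
\end{prop}

The main results follow at once from these two statements, whose proofs take up the rest of the section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $xy$ is never deleted then $b_1(x,y)\ge-\eta$, by (R2).
Hence the left side of \eqref{eq:goal} is
\[ \E_\Q\, e^{b_1(x,y)}\ge e^{-\eta}(1-4\eta)\ge1-\eps. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indep}]
Given a factor of i.i.d.\ with finite clusters and density $\alpha$, use additional labels to assign each cluster to $A$ or to $A'$ by a fair coin.
These two sets have density $\alpha/2$ and no edge joins them.
So \eqref{eq:hyp} fails for them with $\eps=1/2$, which is the claimed bound.
Independent sets are a special case, and each color class of a proper coloring is an independent set.
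\end{proof}

\subsection{Proof of Proposition~\ref{prop:norm}}

The argument is deterministic.
Fix $t$ and $U$, and drop $t$ from the notation.
Let $\sigma$ be the norm of $T$ restricted to $U\times U$, and suppose that $\sigma>s$.
Then $H$ has an edge in $U$, so (R4) gives
\begin{equation}\label{eq:Zsmall}
Z(U)<(\lambda s^2/11)^k .
\end{equation}
Every edge of $H$ has $|b|\le\eta$, and $e^\eta\le2$, so (R3) gives
\begin{equation}\label{eq:star}
\frac1D\sum_{x':\,x'y\in H}f(x')\,c(x,x')\le\frac sk\qquad\text{whenever }xy\in H.
\end{equation}
We contradict \eqref{eq:Zsmall} by finding a random walk in $U$ with high entropy and little overlap.

\paragraph{The walk.}
We use a variant of Parry's chain of maximal entropy \cite{Par}.
By the Perron--Frobenius theorem, the restriction of $T$ has a unit eigenvector $\psi\ge0$ with eigenvalue $\sigma$.
Then $\psi(x)T(x,y)\psi(y)/\sigma$ is a symmetric probability distribution on $U\times U$.
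By symmetry, it gives probability at least $1/2$ to the event
\[ \frac{\psi(x)}{\sqrt{f(x)}}\le\frac{\psi(y)}{\sqrt{f(y)}} . \]
Let $\pi$ be the distribution conditioned on this event, with marginals $\pi_1$ and $\pi_2$.
It is supported on edges of $H$, and
\begin{equation}\label{eq:pi}
\pi(x,y)\le\frac2{\sigma D}\,\psi(x)\psi(y)\sqrt{f(x)f(y)},\qquad\qquad \pi(x,y)\le\frac2{\sigma D}\,f(x)\psi(y)^2 .
\end{equation}
Choose $x_0$ according to $\pi_1$.
Then, for $i=1,\dots,k$, choose $y_i$ according to $\pi(x_{i-1},\cdot)/\pi_1(x_{i-1})$ and $x_i$ according to $\pi(\cdot,y_i)/\pi_2(y_i)$.
Each of the pairs $(x_{i-1},y_i)$ and $(x_i,y_i)$ has law $\pi$.
Write $\bE$ for expectation over this walk.

\paragraph{Its overlap.}
By the second bound in \eqref{eq:pi} and by \eqref{eq:star},
\[ \bE\,c(x_0,x_1)=\sum_{x,y}\frac{\pi(x,y)}{\pi_2(y)}\sum_{x'}\pi(x',y)\,c(x,x')
\le\sum_{x,y}\frac{\pi(x,y)}{\pi_2(y)}\cdot\frac{2s\,\psi(y)^2}{\sigma k}\le\frac2k, \]
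where $(x,y)$ ranges over the support of $\pi$.

Let $P$ be the transition operator of the chain $(x_i)$.
It is self-adjoint on $L^2(\pi_1)$, and $\langle u,Pu\rangle=\bE\big[\bE[u(x_0)\mid y_1]^2\big]$, so its spectrum lies in $[0,1]$.
Hence $\bE[u(x_i)u(x_j)]\le\bE[u(x_0)u(x_1)]$ for all $i<j$ and all real functions $u$.
On $U\times U$, the positive semidefinite kernel $c$ is a sum of kernels of the form $u(x)u(x')$, so it satisfies the same inequality.
Therefore
\begin{equation}\label{eq:overlap}
\bE\sum_{1\le i<j\le k}c(x_i,x_j)\le\binom k2\frac2k\le k .
\end{equation}

\paragraph{Its entropy.}
The probability of the walk that was chosen is
\[ p=\pi_1(x_0)\prod_{i=1}^k\frac{\pi(x_{i-1},y_i)\,\pi(x_i,y_i)}{\pi_1(x_{i-1})\,\pi_2(y_i)} . \]
Using $\pi_1\le1$ and the first bound in \eqref{eq:pi}, we get
\[ \frac1k\,\bE\log p\le\bE\log\frac{4f(x_1)f(y_1)}{\sigma^2D^2}+\bE\log\frac{\psi(x_1)^2}{\pi_1(x_1)}+\bE\log\frac{\psi(y_1)^2}{\pi_2(y_1)} . \]
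The last two terms are at most $0$ by Jensen's inequality, because $\sum\psi^2=1$.
As $f(y_1)\le1/\lambda$,
\begin{equation}\label{eq:entropy}
\bE\log p\le k\,\bE\log\frac{f(x_1)}{D^2}-k\log\frac{\lambda\sigma^2}4 .
\end{equation}

Now let $w$ be the contribution of the chosen walk to $Z(U)$.
By \eqref{eq:overlap}, we have $\bE\log w\ge k\,\bE\log(f(x_1)/D^2)-k$.
Together with \eqref{eq:entropy} and Jensen's inequality, this yields
\[ Z(U)\ge\bE\,\frac wp\ge\exp\big(\bE\log w-\bE\log p\big)\ge\Big(\frac{\lambda\sigma^2}{4e}\Big)^k . \]
Since $\sigma>s$ and $4e<11$, this contradicts \eqref{eq:Zsmall}. \qed

\subsection{Proof of Proposition~\ref{prop:few}}

The influence of the label $z$ at time $t$ is described by the finitely supported vector
\[ \phi^z_t(x):=\sqrt{f_t(x)}\,|a^z_t(x)| . \]
We claim that
\begin{equation}\label{eq:Tphi}
\|T_t\phi^z_t\|\le ns\,\|\phi^z_t\| .
\end{equation}
In case (b), both $\phi^z_t$ and $T_t\phi^z_t$ are supported in $U_z$, so this follows directly from Proposition~\ref{prop:norm}.
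In case (a), let $\mathcal C$ be the cover, and for a vector $u\ge0$ let $u_K$ be its restriction to $K\times\{1,2\}$, for $K\in\mathcal C$.
Each of these sets lies in a window, and together they contain all edges of $\hat G$, so
\[ \langle u,T_tu\rangle\le\sum_{K\in\mathcal C}\langle u_K,T_tu_K\rangle\le s\sum_{K\in\mathcal C}\|u_K\|^2\le ns\,\|u\|^2 . \]
As $T_t$ is symmetric with non-negative entries, $\|T_t\|\le ns$.
This proves \eqref{eq:Tphi}, and it is our only use of (a) or (b).

For $j\in\{0,1,2\}$ define
\[ I_j:=\int_0^1\E\sum_{x\in O}\sum_{z\in\Gamma}\phi^z_t(x)\,(T_t^j\phi^z_t)(x)\,dt=\int_0^1\E\,\langle\phi^o_t,T_t^j\phi^o_t\rangle\,dt . \]
The equality is mass transport: translate the term $(x,z)$ by $z^{-1}$.
Lemma~\ref{lem:basic}(i) gives $I_0\le4\ell$, and then \eqref{eq:Tphi} gives
\begin{equation}\label{eq:I}
I_1\le4\ell ns,\qquad I_2\le4\ell n^2s^2 .
\end{equation}

Put $\tau:=\tau_{xy}\wedge1$, and note that $m_t(x,y)\le e^\eta f_t(x)f_t(y)$ for $t\le\tau$.
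We show that each of the four rules applies at time $\tau$ with $\Q$-probability at most $\eta$.

\paragraph{Rule (R1).}
Under $\Q^{xy}$ the drift of $\log f_t(x)$ is $\frac12\dot c_t(x,x)+\dot b_t(x,y)$.
Hence
\[ \E_\Q\,c_\tau(x,x)=2\,\E_\Q\big[\log f_\tau(x)-b_\tau(x,y)\big]\le2(\ell+\eta)\le4\ell . \]
The same holds for $y$.
By Markov's inequality the probability is at most $8\ell/\Lambda=\eta$.

\paragraph{Rule (R2).}
The density of $\Q^{xy}$ on $\mathcal F_t$ is $m_t(x,y)$, so
\[ \E_\Q\,c_\tau(x,y)=\frac1{2D}\sum_{x\in O}\sum_{y\sim x}\int_0^1\E\big[m_t(x,y)\,\one_{xy\in H_t}\,\dot c_t(x,y)\big]\,dt\le\frac{e^\eta}2I_1\le4\ell ns . \]
The probability is thus at most $4\ell ns/\eta\le\eta$.

\paragraph{Rule (R3).}
Fix a neighbor $x'$ of $y$, possibly equal to $x$, and let $g_t:=f_t(x')e^{-b_t(x',y)}$.
Under $\Q^{xy}$ the drift of $f_t(x')$ is $f_t(x')\big(\dot b_t(x',x)+\dot b_t(x',y)\big)$, so the drift of $g_t$ is $g_t\dot b_t(x',x)$.
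Therefore the drift of $g_t\,c_t(x,x')$ is at most
\[ g_t\,\big(1+c_t(x,x')\big)\,\dot c_t(x,x') . \]
This is always bounded by a constant $M$, which depends on $F$ but not on $\delta$.
While both $xy$ and $x'y$ belong to $H_t$, we have $c_t(x,x')\le\Lambda$ by (R1) and the Cauchy--Schwarz inequality, and so the drift is at most
\[ e^\eta(1+\Lambda)\,f_t(x')\,\dot c_t(x,x') . \]
Once $x'y$ is deleted, its term remains in $J_t(x,y)$ for a time at most $\delta$.
It is then dropped, which can only decrease $J_t(x,y)$.
We also have the identity
\[ \frac1{D^2}\sum_{y,x':\ xy,\,x'y\in H_t}f_t(x)f_t(y)f_t(x')\,\dot c_t(x,x')=\sum_z\phi^z_t(x)\,(T_t^2\phi^z_t)(x) . \]
Integrating the drift up to $\tau$, and changing measure as for (R2), we obtain
\[ \E_\Q\,J_\tau(x,y)\le M\delta+\tfrac12e^{2\eta}(1+\Lambda)I_2\le M\delta+4\Lambda\ell n^2s^2 . \]
The same holds for $J_\tau(y,x)$.
The point is that this bound is quadratic in $s$, while the threshold in (R3) is linear.
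By Markov's inequality and \eqref{eq:param}, the probability is at most
\[ \frac{4kM\delta}s+16k\Lambda\ell n^2s=\frac{4kM\delta}s+0.64\,\eta , \]
which is at most $\eta$ when $\delta$ is small.

\paragraph{Rule (R4).}
By \eqref{eq:Z0} and the maximal inequality for non-negative supermartingales, a given $Z_t(U)$ ever reaches its threshold with $\P$-probability at most $2Ne^{-k}$.
At most $N$ windows contain $x$.
The density of $\Q^{xy}$ on $\mathcal F_\tau$ is $m_\tau(x,y)\le2D^2$.
So by \eqref{eq:large} and \eqref{eq:param} the probability is at most
\[ 4D^2N^2e^{-k}\le4D^{2L+6-10L}\le4D^{-2}\le\eta . \]
Adding the four bounds proves the proposition. \qed

\begin{remark}
Apart from the inequality $\rho^2\ge1/D$, the spectral radius entered only through \eqref{eq:Z0}.
It may therefore be replaced by the norm of the transition matrix restricted to $B(o,L+1)$, which satisfies the same inequality.
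In this form Theorem~\ref{thm:main} also constrains local algorithms on finite Cayley graphs with good expansion.
\end{remark}

\section{Balloons in symmetric spaces}\label{sec:balloons}

Let $\Omega$ be a non-flat symmetric space.
It splits as $\Omega_0\times\R^m$, where $m\ge0$ and $\Omega_0$ is a non-trivial symmetric space of non-compact type.
From now on $C$ may depend on $\Omega$ and on the intensity of the Poisson process, and may change from line to line.
We use four known facts.
\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
\item Some group $\Gamma$ of isometries acts freely, properly discontinuously and cocompactly on $\Omega$ (Borel \cite{Bor}).
\item There is $h>0$ such that $V(r)=e^{hr+O(\log r)}$ as $r\to\infty$ (see Knieper \cite{Kni}).
\item The operator $M_ru(p):=\int_{B(p,r)}u\,d\mu$ on $L^2(\Omega)$ has norm at most $r^Ce^{hr/2}$ for $r\ge2$.
This is a case of the rapid decay property of semisimple Lie groups, which goes back to Herz; see \cite[Theorem 6.1]{CPS}.
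\item $\Omega$ has finite Nagata dimension (Lang and Schlichenmaier \cite[Section 3]{LS}).
That is, there are $n$ and $c_0$ such that for each $r>0$, the space is covered by sets of diameter at most $c_0r$, and any set of diameter at most $r$ meets at most $n$ of them.
\end{enumerate}
The references for (F2) and (F3) concern $\Omega_0$.
Both facts pass to $\Omega$, because a ball of radius $r$ in $\Omega$ lies in a product of two balls of radius $r$, and contains a product of balls of radii $r-1$ and $1$.

Fix a bounded Borel set $\Delta\ni o$ whose $\Gamma$-translates partition $\Omega$, and let $d_0$ be its diameter.

\begin{prop}\label{prop:pair}
Let $r$ be large, and let $\Xi,\Xi'$ be factors of the same marked Poisson process on $\Omega$.
Suppose that almost surely $d(p,p')>r$ whenever $p\in\Xi$, $p'\in\Xi'$ and $p\ne p'$.
Then
\[ \min\big\{\P(\Xi\cap\Delta\ne\emptyset),\ \P(\Xi'\cap\Delta\ne\emptyset)\big\}\le\frac{r^C}{V(r)} . \]
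\end{prop}

\begin{proof}
Let $G_r$ be the Cayley graph of $\Gamma$ in which distinct $g,g'$ are adjacent if $d(go,g'o)\le r-2d_0$.
Points in the cells $g\Delta$ and $g'\Delta$ of adjacent vertices are within distance $r$ of each other.
We estimate the parameters of $G_r$.

Comparing volumes gives $V(r-3d_0)\le(D+1)\mu(\Delta)\le V(r)$, so $D=e^{hr+O(\log r)}$.
Given $u\ge0$ on $\Gamma$, let $\tilde u$ equal $u(g)$ on $g\Delta$.
Then
\[ \mu(\Delta)^2\sum_g\sum_{g'\sim g}u(g)u(g')\le\langle\tilde u,M_r\tilde u\rangle\le\|M_r\|\,\mu(\Delta)\,\|u\|^2 . \]
By (F2) and (F3), it follows that $\rho^2\le r^C/V(r)$.

Next take the cover in (F4) at scale $2r$, and replace each of its members $K$ by the set of $g\in\Gamma$ for which $B(go,r)$ meets $K$.
Every vertex lies in at most $n$ of the new sets.
An edge $gg'$ is contained in the set that comes from any $K\ni go$.
Two orbit points from the same set are joined by a geodesic of length at most $(2c_0+2)r$.
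Cut it into pieces of length at most $r/2$, and move each cut point by at most $d_0$ to an orbit point.
For $r\ge8d_0$, consecutive points are equal or adjacent in $G_r$.
Hence $G_r$ has an $(n,L)$-cover with $L=\lceil4c_0+4\rceil$.

The restrictions of the marked Poisson process to the cells $g\Delta$, translated back to $\Delta$, are i.i.d.\ labels.
So the sets
\[ A:=\{g:\Xi\cap g\Delta\ne\emptyset\},\qquad A':=\{g:\Xi'\cap g\Delta\ne\emptyset\} \]
are factors of i.i.d., and by assumption no edge of $G_r$ joins them.
By Theorem~\ref{thm:main}, inequality \eqref{eq:hyp} fails with $\eps=1/2$.
As $\log D\le Cr$, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
For $r\ge d_0$, an $r$-separated process $\Xi$ has at most one point in $\Delta$, so its intensity is $\P(\Xi\cap\Delta\ne\emptyset)/\mu(\Delta)$.
The upper bound follows from Proposition~\ref{prop:pair} with $\Xi'=\Xi$.
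For the lower bound, give uniform marks to a Poisson process of intensity $1$, and keep the points whose mark is the smallest within distance $r$.
This is Mat\'ern's hard-core process, and its intensity is $(1-e^{-V(r)})/V(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balloons}]
By \cite[Section 2]{ARS}, the process is well defined and $\liminf R_t/t\le2$ almost surely, provided that the space is separable, balls have finite measure, spheres are null, thin annuli have uniformly small measure, and the Poisson process is ergodic under the isometries.
All of this holds in $\Omega$.

The lower bound follows from Theorem~\ref{thm:packing} as it does for trees in \cite{ARS}.
The process $\Pi_t$ is a $2t$-separated Poisson factor, so
\[ \P(R_t\le u)\le t^C\,\frac{V(u)}{V(2t)} \]
for large $t$.
By (F2), this is at most $t^{-2}$ when $u=2t-C'\log t$ and $C'$ is large.
The Borel--Cantelli lemma along integer times and the monotonicity of $R_t$ give $R_t\ge2t-O(\log t)$ almost surely.
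In particular $R_t-t\to\infty$, so every bounded set eventually stays uncovered.
\end{proof}

\begin{remark}
The graphs $G_r$ have $\rho^2\le(\log D)^C/D$.
By Wilf's eigenvalue bound \cite{Wil}, their chromatic number is at most $\rho D+1\le\sqrt D\,(\log D)^C$.
By Corollary~\ref{cor:indep}, a factor of i.i.d.\ coloring needs at least $D/(\log D)^C$ colors, so greedy coloring is optimal up to logarithmic factors.
This includes torsion-free cocompact lattices in $\mathrm{SL}_3(\R)$, which have property (T).
\end{remark}

\paragraph{Stable matchings.}
Pairing the balloons that pop each other gives the one-color stable matching of the Poisson process.
In the two-color stable matching of Holroyd, Pemantle, Peres and Schramm \cite{HPPS}, there are two independent Poisson processes of equal intensity, red and blue, and only balloons of different colors pop each other.

\begin{cor}
In the one-color or two-color stable Poisson matching on a non-flat symmetric space, the distance $X$ from a typical point to its partner satisfies $\P(X>r)\le r^C/V(r)$ for large $r$.
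\end{cor}

\begin{proof}
For one color, the points with $X>r$ are $r$-separated, and Theorem~\ref{thm:packing} applies.
For two colors, let $\Xi$ and $\Xi'$ be the red and the blue points with $X>r$.
They have the same law, and by stability they satisfy the assumption of Proposition~\ref{prop:pair}.
If $\mathcal N$ is the Poisson number of red points in $\Delta$, then
\[ \E|\Xi\cap\Delta|\le r^2\,\P(\Xi\cap\Delta\ne\emptyset)+\E\big[\mathcal N\one_{\mathcal N>r^2}\big]\le\frac{r^C}{V(r)}+Ce^{-r^2}. \qedhere \]
\end{proof}

\paragraph{Random growth rates.}
The last problem in \cite{ARS} asks what happens when the balloons grow at i.i.d.\ random rates, assuming that the process is well defined.
We take this assumption to include that the popping times are an equivariant function of the marked Poisson process.

\begin{cor}
Suppose that the growth rate $\xi>0$ satisfies $\E|\log\xi|^q<\infty$ for some $q>1$, and that the balloon process on a non-flat symmetric space is well defined.
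Then it is transient.
\end{cor}

\begin{proof}
Choose $\theta$ with $1/(1+q)<\theta<1/2$, and then $\kappa$ with $1<\kappa<2(1-\theta)$.
For $j\in\mathbb Z$ let $p_j:=\P(\kappa^j\le\xi<\kappa^{j+1})$.
Since $\sum_jp_j(1+|j|)^q<\infty$ and $q\theta/(1-\theta)>1$, H\"older's inequality gives $\sum_jp_j^\theta<\infty$.

For an integer $u\ge0$, let $\Xi_{j,u}$ be the set of centers with rate in $[\kappa^j,\kappa^{j+1})$ that remain at time $u\kappa^{-j}$.
Their balloons then have radius at least $u$, so $\Xi_{j,u}$ is a $2u$-separated Poisson factor.
Its intensity is therefore at most
\[ C\min\big\{p_j,\ (1+u)^Ce^{-2hu}\big\}\le Cp_j^\theta\,(1+u)^Ce^{-2(1-\theta)hu} . \]
Fix $r>0$.
A balloon with rate in $[\kappa^j,\kappa^{j+1})$ that meets $B(o,r)$ at a time in $[u\kappa^{-j},(u+1)\kappa^{-j})$ has its center in $\Xi_{j,u}\cap B(o,r+\kappa(u+1))$.
By (F2) and the choice of $\kappa$, the expected sizes of these sets are summable over $j$ and $u$.
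So almost surely only finitely many of them are non-empty, and the balloons eventually avoid $B(o,r)$.
\end{proof}

\section{Open problems}

\begin{problem}
Does every factor of i.i.d.\ independent set, in every Cayley graph, have density at most $\rho^{2-o(1)}$ as $\rho\to0$?
\end{problem}

By case (b) of Theorem~\ref{thm:main}, an independent set of density $\rho^{2-\gamma}$ cannot be a factor of radius much less than $\rho^{-\gamma/2}/\log^3D$.

\begin{problem}
For fixed $n$ and $L$, can the bound in Corollary~\ref{cor:indep} be improved to $O(\rho^2\log D)$?
Regular trees show that one logarithm is needed.
\end{problem}

\begin{problem}
Let $\lambda_t$ be the intensity of $\Pi_t$ in a non-flat symmetric space.
Does $\lambda_tV(2t)$ tend to $1$, as a mean-field computation suggests?
\end{problem}

\begin{problem}
Is the Poisson balloon process transient in every homogeneous manifold of exponential growth?
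Our method says nothing about Sol geometry, whose lattices are amenable.
\end{problem}

\end{document}
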